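\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\p}{\partial}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}

\begin{document}

\title[Three dimensional steady Prandtl equation]
{Sharp regularity threshold for the stability of\\ three dimensional steady Prandtl equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Oleinik and Samokhin asked whether the three dimensional Prandtl equation is well-posed. We study this question for steady flows near a two dimensional profile such as the Blasius solution. On a plate of any finite length, the profile is Lipschitz stable under small perturbations of Gevrey class $2$ in the spanwise variable. The index $2$ is optimal for the nonlinear problem: there is instantaneous norm inflation in every Gevrey class $s>2$. Moreover, a generic smooth, compactly supported perturbation of the crossflow admits no $W^{2,\infty}$ solution, even locally. In particular, the finite regularity stability theorem of Shen, Wang and Yang does not hold as stated. The proofs combine Crocco variables, in which the instability of the secondary flow is governed by a complex harmonic oscillator, with a counting argument.
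\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In Prandtl's theory, a fluid of small viscosity adjusts to the no-slip condition inside a thin layer along the wall. Write $(u,v)$ for the velocity along the wall and $w$ for the normal velocity. When the outer flow is constant, a steady layer in three dimensions (3D) is governed by
\begin{equation}\label{P}
\left\{\begin{aligned}
&uu_x+vu_y+wu_z=u_{zz},\qquad uv_x+vv_y+wv_z=v_{zz},\\
&u_x+v_y+w_z=0,\\
&(u,v,w)|_{z=0}=0,\quad \lim_{z\to\infty}(u,v)=(1,0),\quad (u,v)|_{x=0}=(u_0,v_0),
\end{aligned}\right.
\end{equation}
in $\Omega=(0,X)\times\mathbb Y\times(0,\infty)$, where $\mathbb Y=\mathbb R$ or $\mathbb T$. The equations are invariant when the same linear map is applied to $(x,y)$ and to $(u,v)$. Thus the direction of the outer flow is only a normalization.

As background we take a solution $(U,0,W)(x,z)$ of \eqref{P} that is smooth on $[0,X]\times[0,\infty)$ and satisfies
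\begin{equation}\label{H}
U_z>0,\qquad |\p_x^i\p_z^2\log U_z|\le C\ \ (i\le2),\qquad
|\p_x^i\p_z^jU|\le \frac{C_{i,j,n}}{(1+z)^n}\ \ (i+j\ge1,\ n\ge0).
\end{equation}
The main example is the Blasius solution
\[
U=f'\big(z/\sqrt{2(1+x)}\big),\qquad f'''+ff''=0,\quad f(0)=f'(0)=0,\quad f'(\infty)=1,
\]
for which $\p_z^2\log U_z=-U/(2(1+x))$.

\subsection{Main Result}

Shen, Wang and Yang \cite[Theorem 1.1]{SWY} state that two dimensional profiles with Gaussian tails are stable in finite regularity. They work in a box of any size and measure the data by two tangential derivatives of the shear. According to their theorem, smooth data within $\varepsilon^l$ of the profile, $l>1$, produce a solution within $\varepsilon$ of it in $W^{2,\infty}$. We prove this estimate with $l=1$ for data of Gevrey class $2$. We then show that it fails as an a priori estimate in every larger Gevrey class, and that for smooth data a solution need not exist.

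To measure the data, define $Z$ by $u_0(y,z)=U(0,Z)$ and regard
\[
g^{(0)}=(\p_zZ-1,\ v_0/u_0)
\]
as a function of $(y,Z)$. Let $g^{(1)},g^{(2)}$ be its first two $x$-derivatives at $x=0$, computed from the equations \eqref{sys} below. With $m=\min\{Z,1\}$, set
\[
\|h\|_{D_\sigma}^2=\iint\Big(|h|^2+(m^{-2}+Z)^2|h_Z|^2+m^{-2}|h_{ZZ}|^2\Big)m\,e^{\sigma Z^2}dZ\,dy .
\]

\begin{theorem}\label{T1}
Let $X,\rho>0$ and $0<\sigma\le1$, and assume \eqref{H}. There are $\varepsilon_0,C>0$ such that, if $\varepsilon\le\varepsilon_0$ and
\begin{equation}\label{data}
\|\p_y^ng^{(i)}\|_{D_\sigma}\le\varepsilon\rho^{-n}n!^2,\qquad n\ge0,\quad i=0,1,2,
\end{equation}
then \eqref{P} has a solution in $\Omega$ with
\[
\|(u,v)-(U,0)\|_{W^{2,\infty}(\Omega)}\le C\varepsilon .
\]
The solution obeys the Gevrey bound \eqref{ball}, and it is the only solution that does so.
\end{theorem}

The finiteness of the norms in \eqref{data} contains the compatibility conditions at the wall. If $g^{(0)}$ is supported in a fixed strip $0<Z_1\le Z\le Z_2$, it is enough that $\|\p_y^ng^{(0)}\|_{L^2_yH^6_Z}\le c\varepsilon(2\rho)^{-n}n!^2$. No structure is imposed on the crossflow.

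\begin{theorem}\label{T2}
Let $\mathbb Y=\mathbb T$ and assume \eqref{H}. There are $X_n\to0$ and solutions of \eqref{P} for $0<x<X_n$, smooth for $z>0$, with data $(U,U\theta_n)$, such that $\theta_n$ is supported in $1\le z\le3$,
\[
\sup_{i,j}\frac{\rho^{i+j}}{(i!\,j!)^s}\|\p_y^i\p_z^j\theta_n\|_{L^\infty}\longrightarrow0\qquad\text{for all } s>2,\ \rho>0,
\]
and
\[
\|(u_n,v_n)\|_{W^{2,\infty}(\{0<x<X_n,\ 1<z<3\})}\longrightarrow\infty .
\]
\end{theorem}

The third theorem is local and uses no boundary condition.

\begin{theorem}\label{T3}
Let $\mathcal O$ be an open disc in the $(y,z)$ plane. Let $u_0,v_0\in C^\infty(\overline{\mathcal O})$ with $u_0>0$, $\p_zu_0>0$ and $v_0/u_0$ constant. Let $\mathcal D$ be the Fr\'echet space of smooth functions supported in $\overline{\mathcal O}$. For every $\phi$ outside a meagre subset of $\mathcal D$, and every $X>0$, the differential equations in \eqref{P} have no solution
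\[
(u,v)\in W^{2,\infty}((0,X)\times\mathcal O),\qquad w\in L^\infty((0,X)\times\mathcal O),
\]
with $(u,v)|_{x=0}=(u_0,v_0+\phi)$.
\end{theorem}

\begin{corollary}\label{C}
Consider the oblique profile $u=v=U(\frac{x+y}2,z)$ in the box $(0,X)\times(0,Y)\times(0,\infty)$, as in \cite{SWY}. There are data on the face $x=0$, arbitrarily close to the profile in $C^\infty$, that admit no solution with $(u,v)\in W^{2,\infty}$. These data, and their first two $x$-derivatives computed from the equations, agree with the profile outside a fixed compact subset of the open face. Hence \cite[Theorem 1.1]{SWY} does not hold as stated.
\end{corollary}

The proof of the corollary does not depend on the arguments of \cite{SWY}. We only point out one step there that we cannot justify. In Step 5 of the proof of \cite[Theorem 6.1]{SWY}, the lost derivative is absorbed by applying to $\p_yF_+$ a strictly negative upper bound that has been established for $\p_yF$.

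Our results have three limitations. Theorem \ref{T1} prescribes data on one plane and does not treat a lateral inflow face. Its constants depend on $X$, as one expects from the algebraic growth found by Luchini \cite{Lu}. Finally, for $2<s<\infty$ we prove norm inflation but not non-existence.

\subsection{Methodologies of the Proof}

We use $\eta=u$ as the normal variable. The shear $\tau=u_z$ and the flow direction $\theta=v/u$ then satisfy the local system \eqref{Cr}, from which $w$ has disappeared. The equation for $\tau$ contains $\theta_y$, whereas the equation for $\theta$ contains $\tau$ undifferentiated. One derivative is therefore lost in two steps. This is the reason for the index $2$, and we prove Theorem \ref{T1} by measuring $\theta$ with half a derivative more than $\tau$.

Near a non-degenerate critical point of $\theta$ in $\eta$, the linearized system at frequency $k$ reduces after rescaling to
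\begin{equation}\label{toy}
h_t-h_{\xi\xi}+i\xi^2h=Mh,\qquad M=\begin{pmatrix}0&i\\4&0\end{pmatrix},\qquad t=\sqrt k\,x .
\end{equation}
The same scalar operator acts on both components, so the spectrum is explicit. Exactly one mode grows, it is a Gaussian, and all the others decay. A small crossflow does not help, because the scaling $(y,v)\mapsto(y/n,v/n)$ makes any crossflow small.

For Theorem \ref{T2} we prove upper and lower bounds for the linear growth with nearly the same rate. The $j$-th harmonic has a rate only about $\sqrt j$ times that of the first. We can therefore follow the unstable mode from an exponentially small amplitude up to a polynomially small one.

Theorem \ref{T3} needs another idea, since no uniqueness theorem is available for $W^{2,\infty}$ solutions. The dichotomy in \eqref{toy} shows that the difference of two solutions gains regularity when the difference of their data excites the unstable mode. Such a difference is thus controlled, up to any power of the frequency $K$, by $O(K^{5/48})$ of its Fourier coefficients. But every $C^n$ ball contains about $2^{K^{1/8}}$ well separated data of this type. By the pigeonhole principle they cannot all have bounded solutions, and Baire's theorem finishes the proof.

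\subsection{Existing literature}

For steady flow in two dimensions, existence is due to Oleinik, see \cite{OS}. Serrin \cite{Se} proved convergence to the Blasius solution, and Iyer and Masmoudi \cite{IM} justified the Prandtl expansion globally in $x$. The axisymmetric steady expansion is studied in \cite{GLMZ}. The closest work on \eqref{P} is \cite{SWY}, from which we take the stability problem.

For unsteady flow, the instability at a non-degenerate critical point was found by Cowley, Hocking and Tutty \cite{CHT} and proved by G\'erard-Varet and Dormy \cite{GD}. The growing mode of \eqref{toy} is their mode in other variables. Liu, Wang and Yang \cite{LWY1} showed that a secondary flow triggers it in 3D. They also used Crocco's transformation for 3D flows whose direction does not depend on $z$ \cite{LWY2}. For the nonlinear equation, these works and \cite{GN,GuN} rule out Lipschitz dependence in Sobolev spaces. De Anna and Kortum \cite{DK} use an explicit form of the mode to prove non-existence for the linearized equation in Gevrey class $4$. Unsteady well-posedness in Gevrey class $2$ is due to Dietert and G\'erard-Varet \cite{DG} and, in 3D, to Li, Masmoudi and Yang \cite{LMY}. We know of no earlier Gevrey theory for \eqref{P}, and of no earlier result like Theorem \ref{T2} or \ref{T3} for a nonlinear Prandtl system.

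The treatment of harmonics in Theorem \ref{T2} follows the approach of Grenier \cite{Gr} and M\'etivier \cite{Me}. The latter paper also proves non-existence for non-hyperbolic first order systems, by microlocal methods. Comparing the sizes of two sets of functions, as we do for Theorem \ref{T3}, is an idea used by Mandache \cite{Ma} for inverse problems.

Section \ref{s2} transforms the system, and Section \ref{s3} proves Theorem \ref{T1}. Section \ref{s4} studies a critical point of the flow direction. Theorems \ref{T2} and \ref{T3} are proved in Sections \ref{s5} and \ref{s6}. The Appendix contains the product estimates and the proof of Corollary \ref{C}.

\section{Reduction of the system}\label{s2}

\subsection{Crocco variables}

Let $(u,v)\in W^{2,\infty}$ and $w\in L^\infty$ solve the equations in a region where $u$ and $u_z$ are bounded below by a positive constant. Use the coordinates $(x,y,\eta)$ with $\eta=u$, denote $\p_\eta$ by a prime, and set
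\[
\tau=u_z,\qquad\theta=v/\eta,\qquad D=\p_x+\theta\p_y,\qquad\nu=\tau^2/\eta .
\]
The operator $u\p_x+v\p_y+w\p_z-\p_z^2$ annihilates $u$, so it equals $\eta D-\tau^2\p_\eta^2$. Applying it to $v$ and to $z$ gives $Dv=\nu v''$ and $w=\eta Dz+\tau'$. The Jacobian is $z'=1/\tau$, and the $\eta$-component of the velocity is $u_{zz}=\tau\tau'$. The divergence condition therefore reads $\eta(1/\tau)_x+(v/\tau)_y+\tau''=0$ in distributions. Hence
\begin{equation}\label{Cr}
D\tau-\tau\theta_y=\nu\tau'',\qquad Dv=\nu v'' .
\end{equation}
In particular, $\tau,\theta,\theta_y,\theta',\theta''$ are Lipschitz and $\tau''$ is bounded.

Conversely, a solution of \eqref{Cr} yields a solution of the original equations through $z=\int_0^\eta d\eta/\tau$ and $w=\eta Dz+\tau'$. The condition $w|_{z=0}=0$ becomes $\tau'|_{\eta=0}=0$.

\subsection{Perturbation of the background}

Now write $\eta=U(x,Z)$ and $\tau=rU_Z(x,Z)$, so that $r=1+p=\p_zZ$. Put $\kappa=U_{ZZ}/U_Z$ and $B=\kappa-W$. The equation for $U$ gives
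\[
\p_x|_{\eta}=\cT:=\p_x-U^{-1}B\p_Z,\qquad
\tau^2\p_\eta^2=r^2(\p_Z^2-\kappa\p_Z),\qquad U\cT\log U_Z=\kappa_Z .
\]
Dividing \eqref{Cr} by $r^2$, we obtain
\begin{equation}\label{sys}
\cP_0p=\theta_y+(r^{-1}-1)(\theta_y+\kappa_Zp/U),\qquad \cP_2\theta=0 .
\end{equation}
Here $\cP_d=A\cT+V\p_y-\cA_d$ with $A=r^{-2}$, $V=r^{-2}\theta$, and
\[
\cA_d=U^{-1}\big(\p_Z^2+(d/Z+B_d)\p_Z+b_d\big),
\]
\[
B_0=\kappa,\quad b_0=2\kappa_Z,\qquad B_2=2U_Z/U-2/Z-\kappa,\quad b_2=0 .
\]
At the wall, $W$ and $U_{ZZ}=UU_x+WU_Z$ are $O(Z^2)$. Together with \eqref{H}, this gives for $i\le2$ and $f\in\{B,B_0,B_2\}$
\begin{equation}\label{coef}
U\ge m/C,\qquad |\p_x^iU|+ZU_Z+|\p_x^if_Z|\le Cm,\qquad |\p_x^if|\le CZm .
\end{equation}

\section{Estimates in Gevrey class 2}\label{s3}

Constants in this section depend only on $U,X,\rho,\sigma$. Let $b(x)=\sigma e^{-Nx}$ and $\omega=e^{b(x)Z^2}$, with $N$ fixed below. For functions on $(0,T)\times(0,\infty)$, $T\le X$, set $\|g\|_H^2=\iint|g|^2m\omega\,dZ\,dx$ and
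\[
\|g\|_\cW=\|g\|_H+\|g_x\|_H+\|m^{-1}g_{ZZ}\|_H+\|(m^{-2}+Z)g_Z\|_H+\sup_x\|\omega^{1/2}g_Z\|_{L^2}.
\]
If $g\in\cW$, then $|g|\le Ce^{-cZ^2}\|g\|_\cW$, and $g_Z=o(Z)$ at the wall for a.e.\ $x$. By \eqref{coef}, the operators $\cT,\cA_d$ and their first two $x$-derivatives are bounded from $\cW$ to $H$. For functions that also depend on $y$, we take the $L^2_y$ norm of these norms.

\subsection{The degenerate parabolic operators}

\begin{lemma}\label{L1}
There are $N,\lambda_0,\delta_0,C$ with the following property. Let $A,V$ be real and bounded, with $|A-1|\le\delta_0$ and $|A_x|+|V_y|\le1$. Let $\lambda\ge\lambda_0$, $d\in\{0,2\}$ and $I_0=[\frac12,4]$. If $g\in\cW$, $g_y\in H$ and $\lambda Ag+\cP_dg=F$, then
\begin{equation}\label{e0}
\begin{aligned}
\lambda\|g\|_H+\lambda^{1/2}\Big(\|g_Z\|_{L^2(Z\in I_0)}&+\sup_x\|g\|_{L^2(Z\in I_0)}\Big)\\
&\le C\big(\|F\|_H+\lambda^{1/2}\|(m\omega)^{1/2}g(0)\|_{L^2}\big),
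\end{aligned}
\end{equation}
\begin{equation}\label{e1}
\|g\|_\cW\le C\big(\|F\|_H+\lambda\|g\|_H+\|Vg_y\|_H+\|\omega^{1/2}g_Z(0)\|_{L^2}\big).
\end{equation}
If $V=0$, then for every $F\in H$ there is a unique solution $g\in\cW$ with $g(0)=0$.
\end{lemma}

\begin{proof}
\emph{Step 1. Proof of \eqref{e0}.} Let $\varpi=1$ if $d=0$, and $\varpi=Z^2/(Z^2+\ell^2)$ if $d=2$, where $0<\ell\le1$. Multiply the equation by $U\varpi\omega g$ and integrate. The main terms are
\[
\frac12\frac{d}{dx}\int AU\varpi\omega g^2+\int\Big(\lambda+\frac N2bZ^2\Big)AU\varpi\omega g^2+\int\varpi\omega g_Z^2 .
\]
Apart from $F$, the remaining terms are
\[
\int\Big[\varpi_Z-\frac{d\varpi}Z+2bZ\varpi-(A-1)B\varpi\Big]\omega gg_Z
+\frac12\int\big((B+B_d)\varpi\omega\big)_Z\,g^2
\]
and zeroth order terms containing $(AU)_x$, $UV_y$ and $b_d$. Note that
\[
|\varpi_Z-d\varpi/Z|^2\le C\ell^{-3}m\varpi^2,\qquad |Z\varpi_Z|\le2\varpi .
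\]
If $\delta_0^2\le b(X)$, then by \eqref{coef} all these terms are bounded by
\[
\frac12\int\varpi\omega g_Z^2+C\int(\ell^{-3}+bZ^2)m\varpi\omega g^2,
\]
with $C$ independent of $N$. Take $N$ large and $\ell^{-3}=c\lambda$ with $c$ small. We get
\[
\sup_x\int m\varpi\omega g^2+\iint\varpi\omega(\lambda mg^2+g_Z^2)\le C\Big(\lambda^{-1}\|F\|_H^2+\int m\omega g(0)^2\Big).
\]
The factor $\varpi$ is removed by the Hardy inequality
\[
\int_0^\ell Zg^2\le C\ell^{-2}\int_0^{2\ell}Z^3g^2+C\ell\int_0^{2\ell}Z^2g_Z^2 .
\]

\emph{Step 2. Proof of \eqref{e1}.} Fix $y$. Move $\lambda Ag$, $Vg_y$, $b_dg/U$ and $(A-1)\cT g$ to the right side, and multiply by $-(\omega g_Z)_Z$. The main terms are
\[
\frac12\frac d{dx}\int\omega g_Z^2+\frac N2\int bZ^2\omega g_Z^2+\int U^{-1}\omega g_{ZZ}^2 .
\]
The singular drift contributes
\[
\frac d2\int\Big[\frac{\omega_Z}{UZ}-\omega\Big(\frac1{UZ}\Big)_Z\Big]g_Z^2\ge0 .
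\]
The other drift $f=(B+B_d)/U$ contributes $\frac12\int(f\omega_Z-f_Z\omega)g_Z^2$, where $|f|\le CZ$ and $|f_Z|\le C$. This term and $\int U^{-1}\omega_Zg_Zg_{ZZ}$ are bounded by
\[
\frac14\int U^{-1}\omega g_{ZZ}^2+C\int(1+bZ^2)\omega g_Z^2 .
\]
The source is treated by Cauchy--Schwarz. For $N$ large we apply Gronwall's lemma and the Hardy inequality $\int_0^1Z^{-3}g_Z^2\le\int_0^1Z^{-1}g_{ZZ}^2$, and we recover $g_x$ from the equation. This proves \eqref{e1} with the extra term $C\delta_0\|g\|_\cW$, which is absorbed.

\emph{Step 3. Solvability.} Let first $A=1$. Cut off $B$ and $B_d$ near $0$ and $\infty$, which preserves \eqref{coef}, and solve on $[1/n,n]$ with Neumann conditions. Both computations hold there without boundary terms, so we may let $n\to\infty$. A Neumann series gives the case $|A-1|\le\delta_0$.
\end{proof}

\subsection{Gevrey norms}

For $\alpha=(i,j)$ with $i\le2$, write
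\[
n=i+j,\qquad \p^\alpha=\p_x^i\p_y^j,\qquad e_n=e^{-\lambda_0(n+1)x},\qquad M_n=(\rho/2)^n/n!^2 .
\]
Define
\[
|g|_a=\sup_\alpha(n+1)^aM_n\|e_n\p^\alpha g\|_H,\qquad
[g]_a=\sup_\alpha(n+1)^aM_n\|e_n\p^\alpha g\|_\cW,
\]
\[
\|g\|_a=|g|_a+[g]_{a-2},\qquad |h|_a^*=|h|_a+\max_{|\alpha|\le1}\|\p^\alpha h\|_{L^\infty}.
\]
One $y$-derivative costs two units of the index $a$. The next lemma is proved in the Appendix.

\begin{lemma}\label{L2}
Let $a\ge7$. Then
\[
\|fg\|_a\le C\|f\|_a\|g\|_a,\qquad |\cT g|^*_{a-2}+|g_y|^*_{a-2}\le C\|g\|_a,
\]
\begin{equation}\label{comm}
(n+1)^{a-1}M_n\big\|e_n[\p^\alpha,f]h\big\|_H\le C\|f\|_{a-1}|h|^*_{a-2}.
\end{equation}
In particular, $|fh|_{a-1}\le C\|f\|_{a-1}|h|^*_{a-1}$.
\end{lemma}

\begin{proposition}\label{P1}
Let $7\le a\le9$, and let $\delta=\|A-1\|_{a-1}+\|V\|_{a-1}$ be small. Suppose that $|F|_{a-1}<\infty$ and $F=F_x=0$ at $x=0$. Then $\cP_dg=F$ has a unique solution with $g=g_x=g_{xx}=0$ at $x=0$, and $\|g\|_a\le C|F|_{a-1}$.
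\end{proposition}

\begin{proof}
The function $G=e_n\p^\alpha g$ solves $\lambda_0(n+1)AG+\cP_dG=F_\alpha$, where
\[
F_\alpha=e_n\big(\p^\alpha F-[\p^\alpha,A]\cT g-[\p^\alpha,V]g_y-A[\p^\alpha,\cT]g+[\p^\alpha,\cA_d]g\big).
\]
Let $\|g\|_{a,i}$ be the part of $\|g\|_a$ with exactly $i$ derivatives in $x$. The last two commutators involve fewer than $i$ such derivatives of $g$. Hence Lemma \ref{L2} gives
\[
(n+1)^{a-1}M_n\|F_\alpha\|_H\le C\Big(|F|_{a-1}+\delta\|g\|_a+\sum_{i'<i}\|g\|_{a,i'}\Big).
\]
By Lemma \ref{L1},
\[
(n+1)\|G\|_H\le C\|F_\alpha\|_H,\qquad \|G\|_\cW\le C\|F_\alpha\|_H+C\delta\|G_y\|_H .
\]
So $\|g\|_{a,i}$ obeys the same bound. Induction on $i$ and the smallness of $\delta$ give the estimate.

To construct $g$, replace $V\p_y$ by $V$ times the centred difference quotient in $y$. This operator is bounded on $H$. Its symmetric part has norm at most $\|V_y\|_\infty/2$, so Lemma \ref{L1} holds uniformly in the step size, and the modified problem is solvable. Difference quotients in $y$, and in $x$ after extension by zero to $x<0$, show that $\p^\alpha g\in\cW$ for all $\alpha$.

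For $n_0\ge4$, the argument above closes when $|\cdot|_a$ is restricted to $n\le n_0$ and $[\cdot]_{a-2}$ to $n<n_0$. These truncated norms are finite. We let $n_0\to\infty$ and then send the step size to zero. Uniqueness follows from \eqref{e0}.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}

Let $(\bar p,\bar\theta)=g^{(0)}+xg^{(1)}+\frac12x^2g^{(2)}$. By \eqref{data}, $\|(\bar p,\bar\theta)\|_{11}\le C\varepsilon$. Consider the pairs $(p,\theta)$ that agree with $(\bar p,\bar\theta)$ to second order at $x=0$ and satisfy
\begin{equation}\label{ball}
\|p\|_8+\|\theta\|_9\le C_*\varepsilon .
\end{equation}
For such a pair, Lemma \ref{L2} and a geometric series bound $r^{-1}-1$, $A-1$ and $V$ in $\|\cdot\|_8$ by $CC_*\varepsilon$. With these coefficients we solve
\[
\cP_2\theta^+=0,\qquad \cP_0p^+=\theta_y^++(r^{-1}-1)(\theta_y+\kappa_Zp/U).
\]
To do so, apply Proposition \ref{P1} to $\theta^+-\bar\theta$ with $a=9$, and then to $p^+-\bar p$ with $a=8$. The sources vanish to first order at $x=0$ by the definition of $g^{(1)},g^{(2)}$. Since $|\theta^+_y|_7\le C\|\theta^+\|_9$, we get
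\[
\|p^+\|_8+\|\theta^+\|_9\le C\varepsilon+C(C_*\varepsilon)^2 .
\]
Thus \eqref{ball} is preserved if $C_*$ is large and $\varepsilon$ is small.

Now take two pairs and denote differences by a dot. Then $\cP_2\dot\theta^+=-\dot A\,\cT\theta^+-\dot V\theta_y^+$, where $\cP_2$ belongs to one pair and $\theta^+$ to the other. The equation for $\dot p^+$ is similar. Proposition \ref{P1} with $a=8$ and $a=7$, together with Lemma \ref{L2}, gives
\[
\|\dot\theta^+\|_8\le C\varepsilon(\|\dot p\|_7+\|\dot\theta\|_8),\qquad
\|\dot p^+\|_7\le C\|\dot\theta^+\|_8+C\varepsilon(\|\dot p\|_7+\|\dot\theta\|_8).
\]
The set \eqref{ball} is complete for this weaker norm. So it contains exactly one solution of \eqref{sys}.

By \eqref{ball}, the functions $\p^\alpha(p,\theta)$ for $|\alpha|\le2$ and $\p^\alpha\p_Z(p,\theta)$ for $|\alpha|\le1$ are $O(\varepsilon e^{-cZ^2})$; see Subsection \ref{A1}. The equation then gives $U\theta_{ZZ}=O(\varepsilon)$. Hence $z=\int_0^ZdZ/r$ and its inverse are $C\varepsilon$-close to the identity in $W^{2,\infty}$. The estimate follows from $u=U(x,Z)$ and $v=\theta U(x,Z)$. Finally, $\tau'=r_Z+\kappa r$ vanishes at the wall, so $w$ does too. \qed

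\section{Estimates near a critical point}\label{s4}

Set
\[
\mu=e^{i\pi/4},\qquad \gamma=\operatorname{Re}\mu,\qquad \varphi(\xi)=(1,\mu/2)\,e^{-\mu\xi^2/2}.
\]
The matrix $M$ in \eqref{toy} has eigenvalues $\pm2\mu$, and $(1,\mu/2)$ is a left eigenvector for $2\mu$.

Let $I$ be an interval of length at most $1$, and let $\vartheta$ be a real function on $[0,T]\times I$. Assume that $\vartheta,\vartheta',\vartheta''$ have Lipschitz constant at most $L$ and that $|\vartheta''-2|\le\delta$. Assume also that $\vartheta(x,\cdot)$ has a critical point $\eta_c(x)\in I$, with critical value $\vartheta_c(x)$. We consider
\begin{equation}\label{loc}
h_x+ik\vartheta h-h''-\sqrt k\,Mh=F+G',
\end{equation}
where $h,h',F,G$ are square integrable, take values in $\mathbb C^2$, and are compactly supported in $I$. Define
\[
\xi=\operatorname{sgn}(\eta-\eta_c)\sqrt{\vartheta-\vartheta_c},\qquad
\fc(x)=k^{1/8}e^{ik\int_0^x\vartheta_c}\int_I\varphi(k^{1/4}\xi)\cdot h\,\xi'\,d\eta .
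\]
The product is bilinear, and $\fc$ is the amplitude of the unstable mode. Let $\lambda\ge0$. With $\|\cdot\|$ the $L^2$ norm for the weight $e^{-2\lambda x}$, put
\[
E(h)=k^{1/4}\|h\|+\|h'\|,\qquad S=k^{-1/4}\|F\|+\|G\| .
\]

\begin{lemma}\label{L3}
There is an absolute constant $C$ such that, for small $\delta$ and $k\ge k_0(\delta,L)$,
\begin{align}
k^{-1/4}\|\fc_x-\mu\sqrt k\,\fc\|&\le C(\delta E(h)+S),\label{m1}\\
E(h)&\le C\big(k^{1/4}\|\fc\|+\|h(0)\|_{L^2}+S\big).\label{m2}
\end{align}
\end{lemma}

\begin{proof}
\emph{Step 1. The model.} Consider \eqref{toy} on $\mathbb R$ with a source $R$, and let $\fc=\int\varphi\cdot h\,d\xi$. Then $\fc_t-\mu\fc=\langle\varphi,R\rangle$, which is bounded by $C\|R\|_{H^{-1}}$.

The operator $\p_\xi^2-i\xi^2$ generates a contraction semigroup with the Mehler kernel
\[
\Big(\frac{\mu}{2\pi\sinh2\mu t}\Big)^{1/2}
\exp\Big(-\frac\mu2\,\frac{(\xi^2+\zeta^2)\cosh2\mu t-2\xi\zeta}{\sinh2\mu t}\Big).
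\]
As $t\to\infty$, this kernel equals $e^{-\mu t}\sqrt{\mu/\pi}\,e^{-\mu(\xi^2+\zeta^2)/2}+O(e^{-3\gamma t})$ in $L^2(\mathbb R^2)$. Diagonalizing $M$, we see that the semigroup of \eqref{toy} equals
\[
e^{\mu t}\Pi+O(e^{-\gamma t}),
\]
where $\Pi$ is a rank one projection with kernel $\{\fc=0\}$. If $R\in L^2$, Duhamel's formula and Young's inequality give
\[
\|h\|\le C\big(\|\fc\|+\|h(0)\|_{L^2}+\|R\|\big),
\]
uniformly in $\lambda\ge0$. If $R\in L^2_tH^{-1}$, we first subtract the solution of $f_t-f_{\xi\xi}+i\xi^2f+f=R$ with $f(0)=0$. It is bounded in $L^2_tH^1$ by the energy estimate, and it leaves the $L^2$ source $(M+1)f$. A further energy estimate bounds $h_\xi$. After the scaling $(t,\xi)\mapsto(\sqrt k\,x,k^{1/4}\xi)$, these are \eqref{m1} and \eqref{m2} for $\vartheta=\xi^2$.

\emph{Step 2. Reduction to the model.} By Taylor's formula,
\[
\xi=(\eta-\eta_c)\Big(\int_0^1(1-t)\vartheta''(x,\eta_c+t(\eta-\eta_c))\,dt\Big)^{1/2},\qquad \xi'=\frac{\vartheta'}{2\xi}.
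\]
Hence $\xi$ and $\xi'$ are Lipschitz with constant $C_L$, and $\xi'=1+O(\delta)$. In the variable $\xi$, the function $e^{ik\int\vartheta_c}h$ solves \eqref{loc} with $\vartheta=\xi^2$. Up to the phase, its source is
\[
F+\p_\xi\big(\xi'G+(\xi'^2-1)h_\xi\big)+O\big(C_L(|h_\xi|+|G|)\big).
\]
This replaces $S$ by at most $CS+C\delta E(h)+C_Lk^{-1/4}(E(h)+S)$. Step 1 now gives \eqref{m1}, and it gives \eqref{m2} after absorbing $C\delta E(h)$.
\end{proof}

From now on, $\psi\ge0$ is a fixed non-zero function of Gevrey class $3/2$, supported in $(-1,1)$. Since $\operatorname{Re}e^{-\mu\xi^2/2}>0$ for $|\xi|\le2$, there is $c_0>0$, depending only on $\psi$, such that
\begin{equation}\label{cone}
|\fc(0)|\ge c_0\|h(0)\|_{L^2}\qquad\text{if}\quad h(0)=\big(0,\ \psi(\varkappa(\eta-\eta_1))\big),
\end{equation}
provided that $\frac9{10}\le k^{-1/4}\varkappa\le C$ and that $\delta$ and $k^{1/4}|\eta_1-\eta_c(0)|$ are small. Here $c_0$ may also depend on the fixed upper bound $C$.

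\section{Estimates on the unstable modes}\label{s5}

Let $\Theta_0$ be a negative multiple of $\exp(-(1-(Z-2)^2)^{-2})$ on $(1,3)$, and zero elsewhere. We normalize it by $\Theta_0''(2)=2U(0,2)$. This function is of Gevrey class $3/2$, and its only critical point in $(1,3)$ is $Z=2$.

Let $\Theta(x,Z)$ solve $\cT\Theta=\cA_2\Theta$ with data $\Theta_0$, and put $\beta=\cT\Theta$. Proposition \ref{P1}, applied after subtracting the Taylor polynomial, and Lemma \ref{L2} show that $\Theta,\beta,\beta_x$ are bounded. Also $\Theta$ is smooth for $Z>0$, and $\beta(0,2)=2$. With $\theta=\Theta+q$, system \eqref{sys} becomes
\begin{equation}\label{pert}
(\cT+\Theta\p_y-\cA_0)p-q_y=N_1,\qquad(\cT+\Theta\p_y-\cA_2)q-2\beta p=N_2,
\end{equation}
where
\begin{align*}
N_1&=(1-A)(\cT+\Theta\p_y)p-Aqp_y+(r^{-1}-1)(q_y+\kappa_Zp/U),\\
N_2&=(1-A)(\cT+\Theta\p_y)q-Aqq_y+(1-A-2p)\beta .
\end{align*}
Both terms are at least quadratic.

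\subsection{Linear estimates}

At frequency $k>0$, the linear system for $g=(p,\sqrt k\,q)$ is
\begin{equation}\label{lin}
(\cT+ik\Theta-\cA_0)g_1=i\sqrt k\,g_2+F_1,\qquad
(\cT+ik\Theta-\cA_2)g_2=2\sqrt k\,\beta g_1+F_2 .
\end{equation}
For fixed $k$, it is a bounded perturbation of the problems solved in Lemma \ref{L1}.

\begin{proposition}\label{P2}
Fix $\Gamma\ge1$. For small $T$ and large $k$, the following hold on $(0,T)$, with $C$ independent of $T$ and $k$.

\textup{(a)} If $g(0)=0$ and $\frac65\gamma\sqrt k\le\lambda\le\Gamma\sqrt k$, then $\sqrt k\,\|e^{-\lambda x}g\|_H\le C\|e^{-\lambda x}F\|_H$.

\textup{(b)} If $F=0$, $g(0)=(0,\psi(k^{1/4}(Z-2)))$ and $\lambda=\frac9{10}\gamma\sqrt k$, then
\[
k^{1/4}\|e^{-\lambda x}g\|_H+\|g(0)\|_{L^2}\le Ce^{-\lambda T}\Big|\int\varphi_k\cdot g(T)\,dZ\Big| .
\]
Here $\varphi_k$ is supported in $[\frac32,\frac52]$ and satisfies
\[
\|\varphi_k\|_{L^2}+k^{1/8}\|\varphi_k\|_{L^1}+k^{-1/8}\|\p_Z\varphi_k\|_{L^1}\le C .
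\]
\end{proposition}

\begin{proof}
All norms in $x$ carry the factor $e^{-\lambda x}$. Set
\[
\cE=k^{1/4}\|g\|_H+\|g_Z\|_{L^2(Z\in I_0)}+\sup_x\|g\|_{L^2(I_0)},\qquad
S_0=\|g(0)\|_{L^2}+k^{-1/4}\|F\|_H .
\]
Applying \eqref{e0} to $g_2$ and then to $g_1$ gives
\begin{equation}\label{glob}
\cE\le C\big(k^{1/4}\|\beta g_1\|_H+S_0\big).
\end{equation}

\emph{Step 1. Damping by shear.} Let $J\subset(1,3)$ be a compact interval on which $\Theta_0'\ne0$. We claim that, for small $T$,
\begin{equation}\label{shear}
k^{1/4}\|g\|_{L^2(Z\in J)}\le C_Jk^{-1/16}(\cE+S_0).
\end{equation}
On $I_0$, each component $f$ of $e^{-\lambda x}g$ satisfies $f_x+ik\Theta f-U^{-1}f_{ZZ}=R$, with $\|R\|_{L^2}\le Ck^{1/4}(\cE+S_0)$. Write $f^\ell(Z)=f(Z+\ell)$. Let $\chi$ be a cutoff equal to $1$ on $J$ and supported where $\Theta_Z\neq0$. Integrate the equation for $f^\ell\bar f$ against $\chi^2$, and integrate the second derivatives by parts. This gives, with unweighted norms of $f$,
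\[
k\Big|\iint\chi^2(\Theta^\ell-\Theta)f^\ell\bar f\Big|\le C_J(\cE+S_0)^2 .
\]
On the support of $\chi$, the difference $\Theta^\ell-\Theta$ has a fixed sign and is comparable to $\ell$. Also $\|\chi(f^\ell-f)\|\le\ell\,\cE$. Therefore
\[
k\ell\,\|\chi f\|^2\le C_J(1+k^{3/4}\ell^2)(\cE+S_0)^2 .
\]
The choice $\ell=k^{-3/8}$ proves \eqref{shear}.

\emph{Step 2. Localization.} Let $\delta$ be small. Now let $\chi$ be a cutoff equal to $1$ for $|Z-2|\le\delta$ and supported in $|Z-2|<2\delta$. If $T$ is small in terms of $\delta$, then $|\beta|\le\delta$ outside a compact subinterval of $(1,3)$. The part of this subinterval with $|Z-2|\ge\delta$ is covered by \eqref{shear}. For large $k$, \eqref{glob} thus yields
\[
\cE\le C\big(k^{1/4}\|\chi g\|+S_0\big),
\]
with $C$ independent of $\delta$.

In the variable $U(0,2)^{1/2}Z$, the function $h=\chi g$ solves \eqref{loc} with $\vartheta=\Theta$. On the support of $\chi$, the diffusion coefficient, $\vartheta''$ and $2\beta$ differ from $1$, $2$ and $4$ by $O(\delta)$. We put the diffusion error in divergence form. The first order terms and the derivatives of $\chi$ contribute $C_\delta k^{-1/4}\cE$ to $S$. Hence $S\le C(\delta\cE+k^{-1/4}\|F\|_H)$ for large $k$, and Lemma \ref{L3} gives
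\begin{equation}\label{two}
\begin{aligned}
k^{-1/4}\|\fc_x-\mu\sqrt k\,\fc\|&\le C\big(\delta\cE+k^{-1/4}\|F\|_H\big),\\
\cE&\le C\big(k^{1/4}\|\fc\|+S_0\big).
\end{aligned}
\end{equation}

\emph{Step 3. Conclusion.} In case (a) we have $\fc(0)=0$ and $\lambda-\gamma\sqrt k\ge\frac15\gamma\sqrt k$. So $\sqrt k\,\|\fc\|\le C\|\fc_x-\mu\sqrt k\,\fc\|$, and \eqref{two} gives $\cE\le CS_0$.

In case (b), integrating the derivative of $e^{-2\lambda x}|\fc|^2$ and using \eqref{two}, we find
\[
e^{-2\lambda T}|\fc(T)|^2\ge|\fc(0)|^2+\frac\gamma5\sqrt k\,\|\fc\|^2-C\delta\big(\sqrt k\,\|\fc\|^2+\|g(0)\|_{L^2}^2\big).
\]
By \eqref{cone}, the last term is absorbed when $\delta$ is small. Thus $\cE+\|g(0)\|_{L^2}\le Ce^{-\lambda T}|\fc(T)|$. The function $\varphi_k$ is the kernel of the functional $g(T)\mapsto\fc(T)$, and its bounds follow from the Gaussian form of $\varphi$.
\end{proof}

\subsection{Proof of Theorem \ref{T2}}

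Let $k$ be a large integer, and put
\[
T=1/\log k,\qquad \lambda=\tfrac9{10}\gamma\sqrt k,\qquad \Lambda_l=e^{l(1+\lambda(T-x))}.
\]
For real $g=(p,\sqrt k\,q)=\sum_j\hat g_je^{ijky}$ and $l=1,2$, define
\[
\|g\|_{Y_l}=\sum_j\Big(\|\Lambda_{|j|\vee l}\,\hat g_j\|_\cW+(1+|j|)k\,\|\Lambda_{|j|\vee l}\,\hat g_j\|_H\Big).
\]
For sources, define $\|F\|_{Y^*}=\sum_j\|\Lambda_{|j|\vee2}\hat F_j\|_H$.

\emph{Step 1. The linear bound.} We claim that the solution of \eqref{pert} with zero data and a given source $F=(N_1,\sqrt k\,N_2)$ satisfies
\begin{equation}\label{res}
\|g\|_{Y_2}\le C\sqrt k\,\|F\|_{Y^*}.
\end{equation}
Let $\lambda_j=(|j|\vee2)\lambda$, and use the $H$ norm with weight $\Lambda_{|j|\vee2}$. By \eqref{e0},
\[
\lambda_j\|\hat g_{j,1}\|\le C\big(|j|\sqrt k\,\|\hat g_{j,2}\|+\|\hat F_j\|\big),\qquad
\lambda_j\|\hat g_{j,2}\|\le C\big(\sqrt k\,\|\hat g_{j,1}\|+\|\hat F_j\|\big).
\]
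These imply $\lambda_j\|\hat g_j\|\le C\|\hat F_j\|$ if $j=0$ or $|j|\ge j_0$, where $j_0$ is a fixed constant. For $1\le|j|<j_0$, the same bound follows from Proposition \ref{P2}(a) at frequency $|j|k$, because
\[
\tfrac9{10}(|j|\vee2)\ge\tfrac65\sqrt{|j|}.
\]
Now $(1+|j|)k\le C\sqrt k\,\lambda_j$, so \eqref{e1} gives \eqref{res}.

\emph{Step 2. The nonlinear solution.} We have $\Lambda_{|j+j'|\vee2}\le\Lambda_{|j|\vee1}\Lambda_{|j'|\vee1}$. Expand $A$ and $r^{-1}$ in powers of $p$. In each product, estimate one factor in $H$ and the others in $L^\infty$. For $g,\tilde g$ small in $Y_1$, this shows that $F(g)=(N_1,\sqrt k\,N_2)$ satisfies
\[
\|F(g)-F(\tilde g)\|_{Y^*}\le C\big(\|g\|_{Y_1}+\|\tilde g\|_{Y_1}\big)\|g-\tilde g\|_{Y_1}.
\]

Let $g^\flat$ be the solution in Proposition \ref{P2}(b). Put $g^L=2\alpha\operatorname{Re}(g^\flat e^{iky})$, where $\alpha>0$ is chosen so that
\[
\alpha\Big|\int\varphi_k\cdot g^\flat(T)\,dZ\Big|=k^{-25/16}.
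\]
By that proposition and \eqref{e1}, we have $\alpha\le e^{-\lambda T}$ and $\|g^L\|_{Y_1}\le Ck^{-13/16}$. By \eqref{res} and the contraction principle, \eqref{pert} has a solution $g=g^L+R$ with
\[
R(0)=0,\qquad \|R\|_{Y_2}\le Ck^{-9/8}.
\]
This solution is analytic in $y$. It is therefore smooth for $Z>0$, by parabolic regularity in $(x,Z)$. Moreover,
\[
\|\hat R_1(T)\|_{L^2(I_0)}^2\le C\|\hat R_1\|_H\|\p_x\hat R_1\|_H\le Ck^{-1}\|R\|_{Y_2}^2\le Ck^{-13/4}.
\]
Consequently, for large $k$,
\begin{equation}\label{big}
\Big|\int\varphi_k\cdot\hat g_1(T)\,dZ\Big|\ge\tfrac12k^{-25/16}.
\end{equation}

\emph{Step 3. Inflation.} Suppose that the corresponding $(u,v)$ stay bounded in $W^{2,\infty}(\{1<z<3\})$ along a sequence $k\to\infty$. Then $z$ and $\theta$, as functions of $(y,Z)$ at $x=T$, have bounded second $y$-derivatives for $Z\in[\frac32,\frac52]$. So their coefficients at $e^{iky}$ are $O(k^{-2})$.

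Next, $p=1-z_Z+O(p^2)$ and $\|p\|_\infty^2\le Ck^{-13/8}$. Integrating the term $z_Z$ by parts, we bound the left side of \eqref{big} by
\[
C\big(k^{-2}\|\p_Z\varphi_k\|_{L^1}+k^{-13/8}+k^{-3/2}\|\varphi_k\|_{L^1}\big)\le Ck^{-13/8}.
\]
This contradicts \eqref{big}. Hence the $W^{2,\infty}$ norm tends to infinity with $k$.

For each $n$, choose $k=k_n\ge e^n$ so that this norm exceeds $n^2$. Let
\[
(u_n,v_n,w_n)=(u,v/n,w)(x,ny,z),\qquad X_n=T .
\]
These are solutions of \eqref{P} with norm at least $n$. Their data are $(U,U\theta_n)$, where
\[
n\theta_n=\Theta_0(z)+2\alpha k^{-1/2}\psi(k^{1/4}(z-2))\cos(nky).
\]
The Gevrey norm of the last term is at most
\[
\exp\Big(-\frac{9\gamma\sqrt k}{10\log k}+C(nk)^{1/s}+Ck^{1/(4s-6)}\Big).
\]
This tends to zero for every $s>2$. \qed

\section{Estimates on the difference of two solutions}\label{s6}

\subsection{A family of data}

Let $\mathcal F_j$ be the set of $\phi\in\mathcal D$ for which there is a solution in $(0,1/j)\times\mathcal O$ with $\|(u,v)\|_{W^{2,\infty}}+\|w\|_{L^\infty}\le j$. This set is closed, by weak compactness. To prove Theorem \ref{T3}, it suffices to show that it has empty interior.

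Suppose instead that $\phi_0$ is an interior point. By Rolle's theorem, $(v_0+\phi_0)/u_0$ has a critical point in $z$ inside $\mathcal O$. After a small change of $\phi_0$, this point is non-degenerate. There is $n\ge4$ such that $\phi_0+\phi\in\mathcal F_j$ whenever $\phi\in\mathcal D$ and $\|\phi\|_{C^n}\le1/n$. All the corresponding solutions satisfy \eqref{Cr} in a fixed one-sided neighbourhood of the critical point, with uniform bounds.

For $a\neq0$, system \eqref{Cr} is invariant under
\[
(y,v)\mapsto a(y-cx,\ v-c\eta)\qquad\text{and}\qquad(x,y,\tau)\mapsto(a^2x,\ a^2y,\ \tau/|a|).
\]
So we may assume that the critical point is $(y,\eta)=(0,\eta_*)$, and that the data given by $\phi_0$ satisfy
\[
\theta=\theta'=0,\qquad\theta''=2,\qquad\nu=1
\]
at this point. Let $\eta_0(y)$ be the curve of critical points of these data through it.

Let $K$ be a large power of $2$, and let $J=\lfloor K^{1/8}\rfloor$. For $\mathbf s\in\{0,1\}^J$, add $\eta_*\fa_{\mathbf s}\cos Ky$ to the data for $v$, where
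\[
\fa_{\mathbf s}=K^{-n-1}\sum_{l=1}^Js_l\,\psi(K^{1/4}y-2l)\,\psi\big(K^{1/4}(\eta-\eta_0(y))\big).
\]
As $K\to\infty$, these perturbations tend to zero in $C^n$, and their supports shrink to $(0,\eta_*)$. So we can choose one solution for each $\mathbf s$.

Let $(\tau,v)$ and $(\tilde\tau,\tilde v)$ be the solutions for $\mathbf s\ne\tilde{\mathbf s}$. Put $\fa=\fa_{\tilde{\mathbf s}}-\fa_{\mathbf s}$ and $\alpha=\|\fa\|_{L^2}$. Then
\begin{equation}\label{amp}
\alpha\ge cK^{-n-5/4},\qquad\|\nabla\fa\|_{L^2}\le CK^{1/4}\alpha .
\end{equation}
By \eqref{Cr}, the differences $p=(\tilde\tau-\tau)/\sqrt{\eta_*}$ and $q=(\tilde v-v)/\eta_*$ satisfy
\begin{equation}\label{diff}
\begin{aligned}
Dp-\nu p''-aq_y&=c_1p+c_2q,&\qquad p(0)&=0,\\
Dq-\nu q''-\beta p&=c_3q,& q(0)&=\fa\cos Ky .
\end{aligned}
\end{equation}
Here $D$ and $\nu$ belong to the first solution, and
\[
a=\frac{\sqrt{\eta_*}\,\tau}{\eta},\qquad
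\beta=\frac{(\tau+\tilde\tau)\tilde v''}{\sqrt{\eta_*}\,\eta},\qquad c_3=-\tilde\theta_y .
\]
The coefficients $\theta,\nu,a,\beta,c_3$ are Lipschitz and $c_1,c_2$ are bounded, uniformly in $K,\mathbf s,\tilde{\mathbf s}$.

We work in the box $[0,\delta]\times[-\delta,\delta]\times I$, where $I=\{|\eta-\eta_*|\le C_0\delta\}$. The constant $C_0$ is chosen so that $\theta(x,y,\cdot)$ always has a critical point in $I$. For large $K$, we have in this box
\begin{equation}\label{near}
|\theta|+|\theta''-2|+|\nu-1|+|a-1|+|\beta-4|\le C\delta .
\end{equation}
We extend the coefficients to $|y|\ge\delta$ by their values at $y=\pm\delta$.

\subsection{Gain of regularity}

A \emph{cutoff} is a smooth function $\chi_1(x,y)\chi_2(\eta)$ that equals $1$ near $(0,0,\eta_*)$ and vanishes near every face of the box except $x=0$. We write $\chi\prec\chi^*$ if $\chi^*=1$ near the support of $\chi$. Let $\|\cdot\|_{(s)}$ be the norm of $L^2_{x,\eta}H^s_y$, and set
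\[
\cN(\chi)=\|\chi p\|_{(0)}+\|\chi q\|_{(1/2)} .
\]
Below, $C$ is independent of $\delta$ and of the cutoffs, while $C_\delta$ and $\lesssim$ may depend on them. No constant depends on $K,\mathbf s,\tilde{\mathbf s}$.

\begin{proposition}\label{P3}
If $\delta$ is small and $\chi\prec\chi^*$, then for large $K$
\[
\sqrt K\,\alpha+\|\chi p\|_{(1/8)}+\|\chi q\|_{(5/8)}+\|\nabla_{x,\eta}(\chi p,\chi q)\|_{(-1)}\lesssim\cN(\chi^*).
\]
\end{proposition}

\begin{proof}
Put $\cN'=\cN(\chi^*)+K^{1/4}\alpha$ and $(P,Q)=\chi(p,q)$.

\emph{Step 1. Normal derivatives.} For every cutoff $\chi\prec\chi^*$,
\begin{equation}\label{par}
\|(P_x,P',P'')\|_{(-1)}+\|(Q_x,Q',Q'')\|_{(-1/2)}\lesssim\cN' .
\end{equation}
To see this, regard $\chi_1p$ and $\chi_1q$ as functions of $(x,\eta)$ with values in $H^{-1}_y$ and $H^{-1/2}_y$. Each solves an equation $f_x-\nu f''=R$. Near the support of $\chi_2$, the source $R$ is bounded in the respective space by $\cN(\chi^*)$. By \eqref{amp}, the data are $O(K^{1/4}\alpha)$ in $H^1_\eta L^2_y$.

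Give $H^{-s}_y$ the equivalent norm with symbol $(\delta^{-2}+k^2)^{-s/2}$. For $0\le s\le1$, multiplication by $\nu-1$ then has norm $O(\delta)$, by \eqref{near}, duality and interpolation. Apply the $L^2$ maximal regularity of the heat equation to $\zeta^2f$, where $\zeta(\eta)$ equals $1$ on the support of $\chi_2$. The term $(\nu-1)(\zeta^2f)''$ is absorbed. So is the first order commutator, because
\[
\|\zeta f'\|^2\lesssim\|(\zeta^2f)''\|\,\|f\|+\|f\|^2 .
\]
This proves \eqref{par}.

\emph{Step 2. Localization in frequency.} By \eqref{diff},
\[
DP-\nu P''-aQ_y=f_1-2\nu(\chi'p)',\qquad DQ-\nu Q''-\beta P=f_2-2\nu(\chi'q)',
\]
with $\|f_1\|_{(0)}+\|f_2\|_{(1/2)}\lesssim\cN'$. For dyadic $k$, let $\Delta_k$ be a smooth even Fourier multiplier in $y$ at scale $k$. We take its symbol equal to $1$ on $[k/2,2k]$ and supported in $\pm[k/3,3k]$. For a Lipschitz function $c$,
\begin{equation}\label{cm}
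\|[\Delta_k,c]f\|_{(0)}\le C\|c_y\|_\infty k^{s-1}\|f\|_{(-s)},\qquad0\le s\le1 .
\end{equation}
For $s=0$ this is the kernel estimate. The case $s=1$ follows from $[\Delta_k,c]\p_y=[\p_y\Delta_k,c]-\Delta_kc_y$, and the rest by interpolation.

Set $g=(\Delta_kP,\sqrt k\,\Delta_kQ)$, and define $E(g)$ as in Section \ref{s4} with $\lambda=0$, integrating also in $y$. All commutators in the equation for $g$ are $\lesssim\cN'$ in $L^2$. This follows from \eqref{cm} and from \eqref{par}, used with a slightly larger cutoff. Write $(\nu-1)g''=((\nu-1)g')'-\nu'g'$, and treat the cutoff terms in the same way. Using \eqref{near}, we obtain for $k\ge k_0(\delta)$
\begin{equation}\label{blk}
g_x+\theta g_y-g''-\big(k^{-1/2}\p_yg_2,\ 4\sqrt k\,g_1\big)=F+G',
\end{equation}
where $k^{-1/4}\|F\|+\|G\|\le C\delta E(g)+C_\delta\cN'$.

\emph{Step 3. Freezing the coefficient.} Let $\Psi$ be a real Schwartz function with $\|\Psi\|_{L^2}=1$ and spectrum in $[-1,1]$. Put
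\[
\ell=\sqrt{\delta/k},\qquad \Psi_{y_0}(y)=\ell^{-1/2}\Psi((y-y_0)/\ell).
\]
The map $g\mapsto\Psi_{y_0}g$ is an isometry into $L^2(dy_0)$. The frequencies of $\Psi_{y_0}g$ lie in $\pm[k/4,4k]$.

The function $\Psi_{y_0}g$ solves \eqref{blk} with $\theta$ replaced by $\vartheta=\theta(x,y_0,\eta)$, with $F,G$ multiplied by $\Psi_{y_0}$, and with the additional source
\[
(\vartheta-\theta)\Psi_{y_0}g_y+\vartheta\,(\p_y\Psi_{y_0})g-\big(k^{-1/2}(\p_y\Psi_{y_0})g_2,\ 0\big).
\]
Its $L^2$ norm in all variables is at most
\[
C\big(\ell k+\delta/\ell+k^{-1/2}/\ell\big)\|g\|\le C\sqrt{\delta k}\,\|g\| .
\]
Take the Fourier transform in $y$, with dual variable $k'>0$, and multiply the second component by $\sqrt{k'/k}$. For each $(y_0,k')$ we obtain a solution $h$ of \eqref{loc} at frequency $k'$.

Since $h$ vanishes at $x=\delta$, we can integrate \eqref{m1} backward from there. Together with \eqref{m2}, this gives
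\[
|\fc(0)|+k^{1/4}\|\fc\|\le C(\delta E(h)+S),\qquad E(h)\le C(\|h(0)\|_{L^2}+S).
\]
Square and integrate in $(y_0,k')$. Negative frequencies follow by conjugation. After absorbing $C\sqrt\delta\,E(g)$, we arrive at
\begin{equation}\label{fin}
\begin{aligned}
E(g)&\le C\|g(0)\|_{L^2}+C_\delta\cN',\\
\|\fc(0)\|_{L^2(dy_0dk')}&\le C\sqrt\delta\,\|g(0)\|_{L^2}+C_\delta\cN' .
\end{aligned}
\end{equation}

\emph{Step 4. The data.} By \eqref{amp}, $\|g(0)\|_{L^2}\le C\|Q(0)\|_{L^2_\eta H^{1/2}_y}\le C\sqrt K\alpha$ for all $k$. Now take $k=K$. Up to an error $o(\sqrt K\alpha)$ in $L^2(dy_0\,dy\,d\eta)$, \eqref{amp} gives
\[
\Psi_{y_0}g(0)=\big(0,\ \sqrt K\,\fa(y_0,\eta)\Psi_{y_0}(y)\cos Ky\big).
\]
Indeed, removing $\Delta_K$ and freezing $\fa$ produce the relative errors $O(K^{-3/4})$ and $O(\ell K^{1/4})$.

The right side has frequencies $|k'|=K(1+o(1))$. Its profile in $\eta$ is a multiple of $\psi(K^{1/4}(\eta-\eta_0(y_0)))$. Where $\fa\neq0$, the point $\eta_0(y_0)$ is within $O(K^{-n})$ of the critical point of $\vartheta(0,\cdot)$. Thus \eqref{cone} gives
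\[
\sqrt K\alpha\le C\|\fc(0)\|_{L^2(dy_0dk')} .
\]
Fix $\delta$ small. The second line of \eqref{fin} then gives $\sqrt K\alpha\lesssim\cN'$. Hence $\sqrt K\alpha+\cN'\lesssim\cN(\chi^*)$ for large $K$. The first line gives
\[
\|\Delta_kP\|_{(0)}+\sqrt k\,\|\Delta_kQ\|_{(0)}\lesssim k^{-1/4}\cN(\chi^*),\qquad k\ge k_0 .
\]
Summing over $k$ and using \eqref{par} completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{T3}}

Let $l=384(n+3)$, and fix cutoffs $\chi^{l+1}\prec\chi^l\prec\dots\prec\chi^0$. Expand functions on the box in a cosine series in $x$ and a Fourier series in $(y,\eta)$. For functions supported in a fixed compact $y$-interval inside the box, the periodic Sobolev norms are equivalent to those on the line.

Put $R=K^{1/48}$. Let $\Pi_R$ project onto the modes with $y$-frequency at most $R$ and $(x,\eta)$-frequency at most $R^2$. Its rank is $O(R^5)$. We estimate the other modes by Proposition \ref{P3}. Those with $y$-frequency above $R$ gain $R^{-1/8}$, and the rest gain $R^{3/2}R^{-2}$. Hence, for $1\le i\le l$,
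\begin{equation}\label{it}
\cN(\chi^i)\lesssim R^{-1/8}\cN(\chi^{i-1})+R^{1/2}\|\Pi_R(\chi^ip,\chi^iq)\|_{L^2}.
\end{equation}

To each $\mathbf s$ we attach the vector $(\Pi_R(\chi^i\tau,\chi^iv))_{1\le i\le l}$. These vectors lie in a ball of fixed radius in a space of dimension $O(K^{5/48})$. The ball is covered by $\exp(O(K^{5/48}\log K))$ sets of diameter $K^{-n-4}$. For large $K$ this number is smaller than $2^J$, since $J\approx K^{6/48}$. So there are $\mathbf s\ne\tilde{\mathbf s}$ whose vectors are within $K^{-n-4}$ of each other.

For this pair, \eqref{it} gives
\[
\cN(\chi^i)\lesssim K^{-1/384}\cN(\chi^{i-1})+K^{-n-3}.
\]
Since $\cN(\chi^0)\lesssim1$, we get $\cN(\chi^l)\lesssim K^{-n-3}$. A last application of Proposition \ref{P3} gives $\sqrt K\alpha\lesssim K^{-n-3}$, which contradicts \eqref{amp}. Hence every $\mathcal F_j$ is nowhere dense. \qed

\section{Appendix}

\subsection{Proof of Lemma \ref{L2}}\label{A1}

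Let $\alpha'\le\alpha$, $j=|\alpha'|$ and $l=n-j$. Then
\[
\binom\alpha{\alpha'}M_n\le\binom nj^{-1}M_jM_l,\qquad e_n\le Ce_je_l .
\]
Sobolev's inequality in $y$ costs one derivative, that is, a factor $(j+1)^2$ or $(l+1)^2$.

For fixed $y$, the space $\cW$ is an algebra. The only term that needs attention is $m^{-1}f_Zg_Z$. It is controlled by
\[
\sup_Z\frac{f_Z^2}m\le2\int\frac{|f_Zf_{ZZ}|}m\,dZ,
\]
which is integrable in $x$, together with $\sup_x\|\omega^{1/2}g_Z\|_{L^2}$. Apply Sobolev's inequality to the factor with fewer derivatives. The product estimate follows, since $\sum_j(j+1)^{4-a}<\infty$.

The bounds for $|\cT g|_{a-2}$ and $|g_y|_{a-2}$ follow from the definitions. If $G,G_x,G_y,G_{xy}\in\cW$, then $G_{ZZ}$ is bounded in $L^\infty_{x,y}L^2(\omega\,dZ)$. Hence $|G_Z|\le Ce^{-cZ^2}$. Together with the embedding of $\cW$ in $L^\infty$, this gives the $L^\infty$ parts of the norms, using at most three derivatives of $g$.

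For \eqref{comm}, normalize $\|f\|_{a-1}=|h|^*_{a-2}=1$ and let $j<n$. The function $M_le_l\p^{\alpha-\alpha'}f$ is
\[
O(l^{1-a})\text{ in }H,\qquad O(l^{3-a})\text{ in }L^2_yL^\infty,\qquad O(l^{5-a})\text{ in }L^\infty .
\]
The function $M_je_j\p^{\alpha'}h$ is $O(1)$ in $L^\infty$ if $j\le1$. For $j\ge2$ it is $O(j^{2-a})$ in $H$ and $O(j^{4-a})$ in $L^\infty_yH$. After multiplication by $(n+1)^{a-1}$, a term of the Leibniz sum is therefore bounded by
\[
C\ \ (j\le1),\qquad Cn^2\binom nj^{-1}j^{4-a}\ \ (2\le j\le n/2),\qquad Cn\binom nl^{-1}l^{5-a}\ \ (j>n/2).
\]
The sum is bounded for $a\ge7$. If $n\le n_0$ and $n_0\ge4$, at most $n_0-1$ derivatives of $h$ have been used. This justifies the truncation in Proposition \ref{P1}. \qed

\subsection{Proof of Corollary \ref{C}}

Take a small disc $\mathcal O$ in the open face, centred at $(y_0,z_0)$. Theorem \ref{T3} provides arbitrarily small $\phi$ for which there is no solution. In the box, $w=-\int_0^z(u_x+v_y)$ is locally bounded, so the theorem applies. Its conclusion is unaffected by changes of the data outside $\mathcal O$. We use such a change to make the $x$-derivatives agree with the profile outside a compact set.

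Let $\varrho=1/\tau$ and $D_0=\p_x+\p_y$, and let $\varrho_B$ correspond to the profile. By \eqref{Cr}, the values of $D_0^j(\varrho,v)$ at $x=0$ are local expressions in the data. Since $z=\int_0^\eta\varrho\,d\eta$, it suffices to arrange that
\[
I_j(y):=\int_0^1D_0^j(\varrho-\varrho_B)\big|_{x=0}\,d\eta=0,\qquad j=0,1,2 .
\]
Add $\sum_{i=0}^2a_i(y)\psi_i(\eta)$ to $\varrho$, where the $\psi_i$ are smooth and compactly supported below $\mathcal O$. In that region $\theta=1$ and $D_0\varrho=-\eta^{-1}(1/\varrho)''$. So $I_j(y)$ changes by a smooth function of $(y,a(y))$ that involves no derivative of $a$.

Its differential at $a=0$ is $\sum_ia_i\int m_j\psi_i\,d\eta$. Integration by parts gives
\[
m_0=1,\qquad m_1=2\tau^2\eta^{-3},\qquad m_2\sim40\tau^4\eta^{-6}\quad(\eta\to0).
\]
These functions are linearly independent near $\eta=0$. We can therefore choose the $\psi_i$ so that the differential is invertible for $y$ near $y_0$, and we take $\mathcal O$ accordingly small.

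The implicit function theorem now gives $a(y)$ with $I_0=I_1=I_2=0$. This function is small in $C^\infty$ together with $\phi$, and it vanishes outside the projection of $\overline{\mathcal O}$. Because $I_0=0$, the data in $\mathcal O$ are unchanged. \qed

\end{document}
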